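\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\map{\mathrm{map}}
\def\Der{\mathrm{Der}}
\def\Hom{\mathrm{Hom}}
\def\cd{\mathrm{cd}}
\def\fib{\mathrm{fib}}
\def\Kb{\overline{K}}

\begin{document}

\title[Torsion in Function Spaces and a Conjecture of Moore]
{Torsion in the Homotopy Groups of a Function Space and a Conjecture of Moore}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a simply connected finite complex $Y$ with infinite-dimensional rational homotopy has $p$-torsion of arbitrarily large order in its homotopy groups, for every prime $p$. This is the hyperbolic half of Moore's conjecture. More generally, for $X$ finite, we bound the torsion in the homotopy groups of any component of $\map(X,Y)$ from below in terms of the ranks of these groups. Among the consequences, the number of cyclic summands of $\pi_*(Y)$ of order greater than any fixed power of $p$ grows exponentially.
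\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A finitely generated abelian group is determined by its rank and its torsion subgroup. For a space $F$ with finitely generated homotopy groups, write $\rho_n(F)$ for the rank of $\pi_n(F)$. Given a prime $p$, say $F$ \emph{has an exponent at $p$} if a single power of $p$ annihilates the $p$-primary torsion of $\pi_n(F)$ for all $n\geq 2$. A simply connected finite complex $Y$ is \emph{elliptic} if only finitely many of the $\rho_n(Y)$ are non-zero, and \emph{hyperbolic} otherwise.

Let $X$ be a finite complex, and let $\map(X,Y;f)$ be the component of $f\colon X\to Y$ in the space of all maps. The ranks of its homotopy groups are well understood. For $X$ nilpotent, Lupton and Smith showed that
\begin{equation}\label{eq:ranks}
\rho_n\big(\map(X,Y;f)\big)=\dim_\Q H_n\big(\Der(\mathcal M_Y,\mathcal M_X;\mathcal M_f)\big),
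\end{equation}
where the right-hand side is the homology of the derivations along a Sullivan model of $f$. The case $n\geq2$ is in \cite{L-S1} and the case of the fundamental group is in \cite{L-S2}. Our purpose here is to show that these ranks also force the presence of torsion.

When $X$ is a point, this is the subject of a conjecture of J.~C.~Moore (see \cite{N-S, Sel}): \emph{an elliptic complex has an exponent at every prime, and a hyperbolic complex has an exponent at no prime.} Since $\pi_1\big(\map(S^n,Y;0)\big)\cong\pi_{n+1}(Y)$, the conjecture may also be read as a statement about the torsion in fundamental groups of function spaces. We prove its second assertion.

\begin{introtheorem}\label{thm:Moore}
Let $Y$ be a simply connected finite complex with $\pi_*(Y)\otimes\Q$ infinite-dimensional. Then for every prime $p$, the homotopy groups of $Y$ contain $p$-torsion of arbitrarily large order.
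\end{introtheorem}

This is a special case of a result that applies to every component of a function space and also counts the torsion. For a finitely generated abelian group $A$, let $\tau_t(A)$ be the number of cyclic summands of order greater than $p^t$ in the $p$-primary torsion subgroup of $A$.

\begin{introtheorem}\label{thm:main}
Let $X$ be a finite complex, $Y$ a simply connected finite complex and $F=\map(X,Y;f)$. Fix a prime $p$, an integer $t\geq0$ and $\varepsilon>0$. There is a constant $c$ such that, for all sufficiently large $n$,
$$\max_{2\leq j\leq cn}\tau_t\big(\pi_j(F)\big)\ \geq\ 2^{-\varepsilon n}\rho_n(F).$$
In particular, if $\rho_n(F)\neq0$ for infinitely many $n$, then $F$ has an exponent at no prime.
\end{introtheorem}

\begin{remark}
McGibbon and Neisendorfer \cite{M-N} proved that a simply connected finite complex with non-trivial mod $p$ homology has $p$-torsion in infinitely many homotopy groups. Their theorem does not address the order of this torsion. To our knowledge, Theorem~\ref{thm:Moore} was known only for special classes of spaces, even after discarding finitely many primes. These include torsion-free suspensions at odd primes (Selick \cite{Sel}), spaces of category two at large primes (Anick \cite{An}), spaces with $p$-torsion-free loop space homology for $p$ large (Stelzer \cite{St}), and various polyhedral products \cite{H-S-T, El}. Exponential growth of torsion was studied by Huang and Wu \cite{H-W}, and was obtained for many suspensions by Boyde \cite{Boy}. We follow Selick and Boyde in using $K$-theory to detect torsion.
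\end{remark}

\begin{remark}
McGibbon and Wilkerson \cite{M-W} showed that an elliptic complex has an exponent at almost all primes. With Theorem~\ref{thm:Moore}, it follows that Moore's conjecture holds for each $Y$ at all but finitely many primes. We prove nothing about an elliptic complex at its exceptional primes. Huang and Theriault \cite[Conj.~1.6]{H-T} conjecture that a hyperbolic complex has exponentially many summands $\Z/p^t$ for every $p$ and $t$. We obtain this statement with ``of order at least $p^t$'' in place of ``of order $p^t$'' (Corollary~\ref{cor:growth}).
\end{remark}

The paper is organized as follows. In Section~\ref{sec:example} we give a criterion for the existence of torsion and apply it in an example. The criterion compares two numbers. The first measures how efficiently the homotopy classes of infinite order in a loop space are detected by stable maps to spheres. In Section~\ref{sec:loops} we bound this number linearly in the degree. The second is the codegree of a test complex. In Section~\ref{sec:test} we use $v_1$-periodic homotopy theory to build test complexes with few cells whose codegree exceeds any given linear bound. We prove the main results in Section~\ref{sec:proofs}, and Section~\ref{sec:consequences} contains consequences and further examples.

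We close with some notation. The prime $p$ is fixed and may be $2$. We write $v$ for the $p$-adic valuation, $R=\Z_{(p)}$, and $H$ for the Eilenberg--Mac~Lane spectrum of $R$. We put $Q=\Omega^\infty\Sigma^\infty$. Homology theories are reduced, and homotopy classes are based. A spectrum is \emph{$k$-connective} if its homotopy vanishes below degree $k$.

\section{An Example}\label{sec:example}

We first establish the criterion on which the paper rests. Its proof uses only elementary obstruction theory.

A \emph{test complex of length $s$ on $S^n$} is a finite complex $Z$ with subcomplexes
$$S^n=Z^{[0]}\subseteq Z^{[1]}\subseteq\cdots\subseteq Z^{[s]}=Z,$$
where $Z^{[i+1]}$ is obtained from $Z^{[i]}$ by attaching cells along elements of finite order in $\pi_*(Z^{[i]})$. Every stable map $Z\to S^n_{(p)}$ has a degree in $R$ on the subcomplex $S^n$. The \emph{codegree} $\cd(Z)$ is the least valuation of such a degree.

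Say a space $G$ has \emph{defect at most $a$ in degree $n$} if, for every homomorphism $\phi\colon\pi_n(G)\to R$, there is a map $G\to QS^n_{(p)}$ that induces $p^a\phi$ on $\pi_n$.

\begin{proposition}\label{prop:criterion}
Let $G$ be the identity component of a double loop space with finitely generated homotopy groups, and suppose $G$ has defect at most $a$ in degree $n\geq2$. Let $Z$ be a test complex of length $s$ on $S^n$, with $\nu\geq 1$ cells outside $S^n$. If $\cd(Z)>a+st$, then
$$\tau_t\big(\pi_j(G)\big)\geq\rho_n(G)/\nu\quad\text{for some } j<\dim Z.$$
\end{proposition}

\begin{proof}
We may localize $G$ at $p$. Let $\tau$ be the maximum of $\tau_t(\pi_jG)$ over $j<\dim Z$, and suppose that $\nu\tau<\rho_n(G)$. Let $V$ be the $\F_p$-vector space $(\pi_n(G)/\text{torsion})\otimes\F_p$, which has dimension $\rho_n(G)$. The loop multiplication makes
$$A_i=\big\{(x,g)\in\pi_n(G)\times[Z^{[i]},G]\ :\ g|_{S^n}=p^{ti}x\big\}$$
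an abelian group. Let $V_i$ be the image of $A_i$ in $V$ under $(x,g)\mapsto x$, so that $V_0=V$.

Suppose $Z^{[i+1]}$ has $\nu_i$ new cells. Composing $g$ with their attaching maps defines a homomorphism $o\colon A_i\to T$, where $T$ is a product of $\nu_i$ torsion subgroups of homotopy groups of $G$. Put $A_i'=\ker(p^to)$. If $(x,g)\in A_i'$, then $p^tg$ extends over $Z^{[i+1]}$, and so the class of $x$ lies in $V_{i+1}$. The quotient $A_i/A_i'$ embeds in $p^tT$ and is therefore generated by at most $\nu_i\tau$ elements. Hence $\dim V_{i+1}\geq\dim V_i-\nu_i\tau$.

It follows that $V_s\neq0$. Choose $(x,g)\in A_s$ with $x$ non-zero in $V$, and choose $\phi\colon\pi_n(G)\to R$ with $\phi(x)=1$. Let $\xi\colon G\to QS^n_{(p)}$ induce $p^a\phi$. The adjoint of $\xi\circ g$ is a stable map $Z\to S^n_{(p)}$ of degree $p^{a+st}$ on $S^n$. This contradicts the hypothesis on $\cd(Z)$.
\end{proof}

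Now take $Y=S^3\vee S^3$ and $p$ odd. By the Hilton--Milnor theorem, $G=\Omega^2Y$ is a weak product of spaces $\Omega^2S^{2k+1}$, and every $k\geq1$ occurs. The stabilization maps $\Omega^2S^{2k+1}\to QS^{2k-1}$ show that $G$ has defect zero in each odd degree. Gray \cite{Gr} found an element $\alpha\in\pi_*(S^{2m+1})$ whose stable class has order $p^m$. The mapping cone of $\alpha$ is a test complex of length one and codegree $m$. Proposition~\ref{prop:criterion} then gives torsion of order at least $p^m$ in $\pi_*(Y)$, for every $m$.

Two obstacles stand in the way of repeating this argument for a general $Y$. First, there is no product decomposition from which to read off the defect. Finiteness of $Y$ must enter at this point, because $BU$ has infinitely many non-zero homotopy groups and no torsion in any of them. Second, our bound for the defect in degree $n$ will be about $n\cdot\dim Y$, while Gray's elements give codegree only $n/2$. The next two sections deal with these obstacles in turn.

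\section{Loop Spaces and Maps to Spheres}\label{sec:loops}

We begin by showing that the Hurewicz map of any loop space is split up to a controlled power of $p$. The underlying observation, familiar from Lazard's work \cite{La}, is that a congruence subgroup of a unipotent group is the exponential of a lattice.

For a free group $\Gamma$, write $\gamma_j\Gamma$ for the lower central series and $I(\Gamma)$ for the augmentation ideal of $R[\Gamma]$. We use the following theorems of Magnus and Witt \cite[Ch.~5]{M-K-S}. The graded ring associated to the powers of $I(\Gamma)$ is the tensor algebra on $\Gamma_{ab}\otimes R$. The map $g\mapsto g-1$ identifies $(\gamma_j\Gamma/\gamma_{j+1}\Gamma)\otimes R$ with the degree $j$ part of the free Lie algebra, and this is a direct summand of the $j$th tensor power.

\begin{lemma}\label{lem:log}
Fix $m\geq1$ and put $c=2^{m+1}$. There are a functor $P$ from free groups to groups, a natural homomorphism $\iota\colon\Gamma\to P(\Gamma)$, and a natural map of pointed sets $\kappa\colon I(\Gamma)\to P(\Gamma)$ with the following properties.
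\begin{enumerate}
\item[(a)] There is a natural filtration $P(\Gamma)=P_1\supseteq\cdots\supseteq P_c=\{1\}$ by normal subgroups, with $\iota(\gamma_j\Gamma)\subseteq P_j$, such that $\iota$ induces isomorphisms $(\gamma_j\Gamma/\gamma_{j+1}\Gamma)\otimes R\cong P_j/P_{j+1}$ for $j<c$.
\item[(b)] $\kappa(g-1)=\iota(g)^{p^{m+1}}$ for all $g\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The nilpotent algebra $A=I(\Gamma)/I(\Gamma)^c$ is free over $R$, so it embeds in $A\otimes\Q$. Let $\iota\colon\Gamma\to1+A$ be the evident homomorphism. Let $\mathfrak n\subseteq A\otimes\Q$ be the rational Lie algebra generated by the elements $\log\iota(g)$, and put
$$P(\Gamma)=(1+A)\cap\exp\mathfrak n,\qquad P_j=P(\Gamma)\cap(1+A^j).$$
By the Campbell--Hausdorff formula, $P(\Gamma)$ is a group, and $\mathfrak n$ is generated by the logarithms of a basis of $\Gamma$. These logarithms freely generate $A\otimes\Q$ as a truncated associative algebra. Thus, for $g\in P_j$, the class of $g-1$ in $A^j/A^{j+1}$ is a rational Lie element with coefficients in $R$. It therefore lies in the summand $(\gamma_j\Gamma/\gamma_{j+1}\Gamma)\otimes R$. The binomial series shows that $P_j$ is closed under raising to powers in $R$. Since $P_j$ contains $\iota(\gamma_j\Gamma)$, the whole summand is attained. This proves (a).

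For $k<c$ we have $v(k)\leq m$, and so $p^{m+1}\log\iota(g)\in pA$. As $I(\Gamma)$ is free on the elements $g-1$ with $g\neq1$, we obtain a natural $R$-linear map
$$\lambda\colon I(\Gamma)\to\mathfrak n\cap pA,\qquad\lambda(g-1)=p^{m+1}\log\iota(g).$$
Since $p^k/k!\in R$ for all $k$, the exponential carries $\mathfrak n\cap pA$ into $P(\Gamma)$. Then $\kappa=\exp\circ\lambda$ satisfies (b).
\end{proof}

\begin{proposition}\label{prop:Hurewicz}
Fix $m\geq1$. There is a homotopy functor $P$ from simply connected pointed spaces to loop spaces, with a natural loop map $\iota\colon\Omega Y\to P(Y)$, such that $\iota$ induces $\pi_i(\Omega Y)\otimes R\cong\pi_i(P(Y))$ for $i\leq m$. Moreover, the composite of $\iota$ with the $p^{m+1}$-th power map factors naturally as
$$\xymatrix{\Omega Y\ar[r]^-{h}&\Omega^\infty(H\wedge\Sigma^\infty\Omega Y)\ar[r]^-{\kappa}&P(Y),}$$
where $h$ is the Hurewicz map.
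\end{proposition}

\begin{proof}
Let $\Gamma$ be Kan's loop group on the complex of singular simplices of $Y$ whose $1$-skeleton lies at the base point. It is a functorial model for $\Omega Y$, and is a free simplicial group with $\Gamma_0=\{1\}$. The map $\Gamma\to I(\Gamma)$, $g\mapsto g-1$, is a model for $h$. Apply Lemma~\ref{lem:log} in each simplicial degree. Weak equivalences of free simplicial groups are simplicial homotopy equivalences, so the result is a homotopy functor. Part (b) gives the factorization.

By part (a) and the five lemma, $\pi_*(\Gamma/\gamma_c\Gamma)\otimes R\cong\pi_*(P(\Gamma))$. Curtis's connectivity theorem \cite{Cu} implies that $\gamma_c\Gamma$ is $m$-connected for $c=2^{m+1}$. Hence $\pi_i(\Gamma)\cong\pi_i(\Gamma/\gamma_c\Gamma)$ for $i\leq m$.
\end{proof}

We also need the stable counterpart, in a crude form. Much sharper bounds are given by Mathew \cite{Mat}.

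\begin{lemma}\label{lem:stable}
Let $T$ be a finite spectrum with cells of dimension at most $D$, where $D\geq 0$. If $n\geq0$ and $u\in H^n(T;R)$, then $p^Du$ is the pullback of the fundamental class by a map $T\to S^n_{(p)}$.
\end{lemma}

\begin{proof}
Let $E$ be the fibre of $S^0_{(p)}\to H$, a $1$-connective spectrum. By Cartan's calculation \cite{Ca}, $\pi_i(H\wedge H)$ is annihilated by $p$ for $i>0$. Thus the $H$-module $E\wedge H$ is a wedge of suspensions of $H\F_p$, and its identity map is annihilated by $p$.

The obstruction to lifting $u$ is a class $o\in[T,\Sigma^{n+1}E]$. The cofibre sequences $E^{\wedge(j+1)}\to E^{\wedge j}\to E^{\wedge j}\wedge H$, for $j\geq1$, show by induction that $p^Do$ lifts to $\Sigma^{n+1}E^{\wedge(D+1)}$. This spectrum is $(D+1)$-connective, so $p^Do=0$.
\end{proof}

\begin{theorem}\label{thm:defect}
Let $X$ be a finite complex of dimension $d$, let $Y$ be a simply connected finite complex of dimension $N\geq2$, and let $F=\map(X,Y;f)$. For each $n\geq2$, the space $\Omega F$ has defect at most $N(n+d)+2$ in degree $n$.
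\end{theorem}

\begin{proof}
We use the Goodwillie--Arone tower of $\Sigma^\infty\Omega Y$ \cite{Ar, A-K}. It is natural in the pointed space $Y$, its $i$th layer is $(\Sigma^{-1}\Sigma^\infty Y)^{\wedge i}$, and it converges for $Y$ simply connected. Let $T(Y)$ be its $k$th stage, with $k=n+d$. Then $T(Y)$ is a finite spectrum with cells of dimension at most $k(N-1)$, and the fibre of $\Sigma^\infty\Omega Y\to T(Y)$ is $(k+1)$-connective.

For a homotopy functor $\mathcal F$ of pointed spaces, let $\mathcal F_X$ be the homotopy limit over $x\in X$ of $\mathcal F(Y,f(x))$. This is the space, or spectrum, of sections of the family over $X$ with these fibres. In particular, $\Omega_X=\Omega F$. (For Theorem~\ref{thm:Moore}, $X$ is a point and this construction can be ignored.) Attaching an $i$-cell to a subcomplex $X'$ gives a fibre sequence
$$\Omega^i\mathcal F(Y)\to\mathcal F_{X'\cup e^i}\to\mathcal F_{X'}.$$
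Take $P$ from Proposition~\ref{prop:Hurewicz} with $m=n+d+1$. Induction over the cells of $X$ gives the following.
\begin{enumerate}
\item[(i)] $T_X$ is a finite spectrum with cells of dimension at most $k(N-1)$, and $(H\wedge T)_X\simeq H\wedge T_X$.
\item[(ii)] $\pi_n\big((H\wedge\Sigma^\infty\Omega)_X\big)\to\pi_n\big((H\wedge T)_X\big)=H_n(T_X;R)$ is an isomorphism.
\item[(iii)] $\iota$ induces an isomorphism $\pi_n(\Omega F)\otimes R\to\pi_n(P_X)$.
\end{enumerate}
The natural map $\Omega Y\to\Omega^\infty T(Y)$ gives a map $\eta\colon\Omega F\to\Omega^\infty T_X$. Let $\bar h\colon\pi_n(\Omega F)\to H_n(T_X;R)$ be $\eta_\#$ followed by the stable Hurewicz homomorphism. Under (ii), $\bar h$ is the map induced by $h$. By (iii) and Proposition~\ref{prop:Hurewicz}, the map $\kappa$ induces a homomorphism
$$\bar\kappa\colon H_n(T_X;R)\to\pi_n(\Omega F)\otimes R\quad\text{with}\quad\bar\kappa\circ\bar h=p^{n+d+2}.$$

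Given $\phi\colon\pi_n(\Omega F)\to R$, choose $u\in H^n(T_X;R)$ that evaluates as $\phi\circ\bar\kappa$ on $H_n(T_X;R)$. By Lemma~\ref{lem:stable}, $p^{k(N-1)}u$ is represented by a map $\xi\colon T_X\to S^n_{(p)}$. Then $\Omega^\infty\xi\circ\eta$ induces $p^a\phi$ on $\pi_n$, where $a=(n+d)(N-1)+n+d+2=N(n+d)+2$.
\end{proof}

\section{Test Complexes and Periodic Homotopy}\label{sec:test}

In this section we build a complex on $S^{2m}$ in which each additional cell raises the codegree by nearly $m$. We first recall the facts we need from $v_1$-periodic homotopy theory.

Let $K$ denote $p$-adic complex $K$-theory and $L$ the $K(1)$-localization of spectra. Put $M^b_r=S^{b-1}\cup_{p^r}e^b$. For a spectrum $E$, write
$$K_b(E;\Z/p^r)=[M^b_r,K\wedge E],\qquad\Kb_*(E)=K_*(E;\Z/p^\infty).$$
These groups are unchanged by $L$. We identify degrees of equal parity by Bott periodicity.

\smallskip
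\noindent(P1) \cite{Bo87, Ku} The Bousfield--Kuhn functor $\Phi$ takes pointed spaces to $K(1)$-local spectra. It preserves fibre sequences, and $\Phi\Omega^\infty\simeq L$ naturally. The map $W\to QW$ thus induces a natural map $\sigma\colon\Phi W\to L\Sigma^\infty W$.

\smallskip
\noindent(P2) \cite{Bo87, Ku} There is a natural isomorphism
$$[M^b_r,\Phi W]\cong\operatorname{colim}_i\,[M_r^{b+iq},W],$$
where the colimit is formed with an Adams self-map of even degree $q$. For $W=\Omega^\infty E$ it is compatible with $E\to LE$. After passing to an iterate, we may assume that the Adams map induces the periodicity isomorphism in $K$-theory.

\smallskip
\noindent(P3) If $z\in K_b(E;\Z/p^r)$ is fixed by the Adams operations $\psi^k$ for all integers $k$ prime to $p$, then $2z$ lies in the image of $[M^b_r,LE]$. Indeed, for odd $p$, $LE$ is the fibre of $\psi^k-1$ on $L(K\wedge E)$ for a suitable $k$. For $p=2$, it is the fibre of $\psi^3-1$ on $L(KO\wedge E)$ \cite{Bo79}. In that case the realification of $z$ lifts to $LE$, and its complexification is $z+\psi^{-1}z=2z$.

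\smallskip
\noindent(P4) For $k\geq1$, the group $\Kb_0(\Phi S^{2k+1})$ is zero, $\Kb_1(\Phi S^{2k+1})$ is cyclic of order $p^k$, and $\sigma$ maps the latter injectively into $\Kb_1(S^{2k+1})$. This is the $K$-theoretic form of the theorems of Mahowald \cite{Mah} for $p=2$ and Thompson \cite{Th} for odd $p$; see also \cite{Da, Bo99}. With $B=(B\Sigma_p)_{(p)}$, those theorems identify $\sigma$ with the $(2k+1)$-fold suspension of the $K(1)$-localization of the inclusion of the $2k(p-1)$-skeleton of $B$ into $B$.

\smallskip
Let $Z$ be a finite connected complex with only even-dimensional cells. Put $\Lambda(Z)=K_0(Z)=\Hom(K^0(Z),\Z_p)$, so that $\Kb_0(Z)=(\Lambda(Z)\otimes\Q)/\Lambda(Z)$. For any integer $k$, let $\Psi^k$ be the transpose of the operation $\psi^k$ on $K^0(Z)$. A map $u\colon S^{2m}\to Z$ defines a class $u\in\Lambda(Z)$ with $\Psi^ku=k^mu$. For $k$ prime to $p$, a class $z\in K_{2m}(Z;\Z/p^r)=\Lambda(Z)/p^r$ is fixed by $\psi^k$ exactly when $\Psi^kz=k^mz$.

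The next observation is the starting point of Bousfield's calculation of $K^*(\Phi W)$ for finite $H$-spaces \cite{Bo99}.

\begin{lemma}\label{lem:psi}
The image of $\sigma\colon\Kb_0(\Phi Z)\to\Kb_0(Z)$ lies in the kernel of $\Psi^p$.
\end{lemma}

\begin{proof}
The self-map $\psi^p$ of the space $BU^\wedge_p$ induces multiplication by $p^i$ on $\pi_{2i}$. It is therefore zero on mod $p^r$ homotopy in high degrees, for each $r$. By (P2), $\Phi(\psi^p)\colon K\to K$ is zero on homotopy groups. Self-maps of $K$ are determined by their effect on homotopy groups, so $\Phi(\psi^p)$ is null.

Regard $\zeta\in K^0(Z)$ as a map $Z\to BU_p^\wedge$. Then $\sigma^*\zeta=\Phi(\zeta)$, and so $\sigma^*(\psi^p\zeta)=\Phi(\psi^p)\circ\Phi(\zeta)=0$. Hence the image of $\sigma$ in $\Kb_0(Z)=\Hom(K^0(Z),\Z/p^\infty)$ annihilates $\psi^pK^0(Z)$.
\end{proof}

We will show that, for the complexes we construct, the image in Lemma~\ref{lem:psi} is nearly the whole kernel. This allows us to attach a cell that, in effect, inverts $\Psi^p$ on a given class. Doing so multiplies the denominator of its bottom coordinate by nearly $p^m$, and the step can be repeated.

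\begin{theorem}\label{thm:test}
Let $m\geq2$ and $J\geq1$. There is a complex
$$Z=S^{2m_0}\cup e^{2m_1}\cup\cdots\cup e^{2m_J},\qquad m=m_0<m_1<\cdots<m_J,$$
with the following properties. There are maps $u_i\colon S^{2m_i}\to Z$, with $u_0$ the inclusion, whose classes form a basis of $\Lambda(Z)\otimes\Q$. There is an element of $\Lambda(Z)$ whose $u_0$-coordinate has valuation at most $2J^3-Jm$.
\end{theorem}

\begin{proof}
For $j=0,\ldots,J$ we construct the subcomplex $Z_j$ with top cell $e^{2m_j}$ and the map $u_j\colon S^{2m_j}\to Z_j$, so that $u_0,\ldots,u_j$ is a basis of $\Lambda_j\otimes\Q$, where $\Lambda_j=\Lambda(Z_j)$. We also construct an integer $r_j\geq0$, an element $z_j\in\Lambda_j$, and an auxiliary space $B_j$ with a map
$$b_j\colon B_j\to\Omega^{2j+2}Z_j.$$
Put $C_j=\Sigma^{2j+2}\Phi B_j$. Then $b_j$ induces maps $C_j\to\Phi Z_j\to L\Sigma^\infty Z_j$. Write $y^{(i)}$ for the $u_i$-coordinate of $y\in\Lambda_j\otimes\Q$, and put $D_j=\sum_{i\leq j}(r_i+Jm_i)$. Our inductive hypotheses are the following.
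\begin{enumerate}
\item[(a)] $\Kb_1(C_j)=0$, and $\Kb_0(C_j)$ has order $\prod_{i\leq j}p^{m_i-i-1}$ and maps injectively to $\Kb_0(Z_j)$.
\item[(b)] $m_{i+1}\equiv m_i \pmod{(p-1)p^{D_i}}$ for $i<j$.
\item[(c)] $v\big(z_j^{(i)}\big)\geq-r_i-(j-i)m_i$ for $i\leq j$.
\item[(d)] $v\big(z_j^{(0)}\big)\leq\binom{j+2}{3}+j-jm$.
\end{enumerate}
Since $\binom{J+2}{3}+J\leq2J^3$, the theorem follows from (d) with $j=J$.

To begin, take $Z_0=S^{2m}$, $r_0=0$ and $z_0=u_0$. Let $B_0=\Omega S^{2m-1}$, and let $b_0$ be the loop of the suspension map. Here (a) holds by (P4). Now assume the hypotheses for some $j<J$, and put $\ell=2j+2$.

\smallskip
\emph{Step 1: a class in $K$-theory.} The operator $\Psi^p$ has eigenvalues $p^{m_0},\ldots,p^{m_j}$ on $\Lambda_j\otimes\Q$. Its kernel on $\Kb_0(Z_j)$ is thus the group $(\Psi^p)^{-1}\Lambda_j/\Lambda_j$, of order $\prod_{i\leq j}p^{m_i}$. By Lemma~\ref{lem:psi} and (a), $\Kb_0(C_j)$ is a subgroup of this kernel of index $p^\lambda$, where $\lambda=\sum_{i\leq j}(i+1)=\binom{j+2}{2}$. Therefore
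$$y=p^{\lambda}(\Psi^p)^{-1}z_j\in\Lambda_j\otimes\Q$$
represents an element of $\Kb_0(C_j)$. Its coordinates are
\begin{equation}\label{eq:coordinates}
y^{(i)}=p^{\lambda-m_i}z_j^{(i)}.
\end{equation}
By (c), we have $v(y^{(i)})\geq-r_i-Jm_i\geq-D_i$. By (b), we have $k^{m_i}\equiv k^{m_j}\pmod{p^{D_i}}$ for $i\leq j$ and $k$ prime to $p$. As each $u_i$ lies in $\Lambda_j$, it follows that
\begin{equation}\label{eq:invariant}
(\Psi^k-k^{m_j})\,y=\sum_{i\leq j}(k^{m_i}-k^{m_j})\,y^{(i)}u_i\ \in\ \Lambda_j.
\end{equation}

\smallskip
\emph{Step 2: a homotopy class.} Choose $r=r_{j+1}\geq1$ with $p^ry\in\Lambda_j$. Since $\Kb_1(C_j)=0$, the group $K_{2m_j}(C_j;\Z/p^r)$ is the subgroup of $\Kb_0(C_j)$ annihilated by $p^r$. It therefore embeds in $K_{2m_j}(Z_j;\Z/p^r)=\Lambda_j/p^r$, and it contains the class of $p^ry$. By \eqref{eq:invariant}, this class is fixed by $\psi^k$ for all $k$ prime to $p$. By (P3), the class of $2p^ry$ comes from an element of
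$$[M_r^{2m_j},C_j]=[M_r^{2m_j-\ell},\Phi B_j].$$
By (P2), this element is represented by a map of spaces
$$\alpha\colon M_r^{2m_{j+1}-\ell}\to B_j,$$
where we may take $m_{j+1}$ as large as we like and congruent to $m_j$ modulo $(p-1)p^{D_j}$. This gives (b). Put $e=2m_{j+1}$, and let $\bar\beta\colon M_r^{e}\to Z_j$ be adjoint to $b_j\circ\alpha$. By the naturality in (P2), the class of $\bar\beta$ in $K_e(Z_j;\Z/p^r)=\Lambda_j/p^r$ is $2p^ry$.

\smallskip
\emph{Step 3: the new cell.} Let $\beta$ be the restriction of $\bar\beta$ to $S^{e-1}$, and let $Z_{j+1}$ be the mapping cone of $\beta$. We obtain a map of cofibre sequences
$$\xymatrix{S^{e-1}\ar[r]\ar@{=}[d]&M_r^e\ar[r]\ar[d]^{\bar\beta}&S^e\ar[d]^{u_{j+1}}\\
S^{e-1}\ar[r]^{\beta}&Z_j\ar[r]&Z_{j+1}.}$$
The map $u_{j+1}$ has degree $\pm p^r$ on the top cell, so $u_0,\ldots,u_{j+1}$ is a basis of $\Lambda_{j+1}\otimes\Q$. The right-hand square shows that $u_{j+1}\equiv2p^ry$ modulo $p^r\Lambda_{j+1}$. Hence
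$$z_{j+1}=p^{-r}u_{j+1}-2y$$
lies in $\Lambda_{j+1}$. Now (c) and (d) for $j+1$ follow from \eqref{eq:coordinates}, using $v(2)\leq1$ and $\binom{j+2}{3}+\lambda=\binom{j+3}{3}$.

\smallskip
\emph{Step 4: the new auxiliary space.} Put $a=e-\ell-1=2(m_{j+1}-j-2)+1$, and let $\alpha_0\colon S^a\to B_j$ be the restriction of $\alpha$ to the bottom cell. By the definition of $\beta$, there is a commutative diagram
$$\xymatrix{S^a\ar[r]\ar[d]_{\alpha_0}&\Omega^\ell S^{e-1}\ar[r]\ar[d]^{\Omega^\ell\beta}&\Omega^\ell QS^{e-1}\ar[d]^{\Omega^\ell Q\beta}\\
B_j\ar[r]^-{b_j}&\Omega^\ell Z_j\ar[r]&\Omega^\ell QZ_j.}$$
The canonical map $\fib(\beta)\to\Omega Z_{j+1}$ is compatible with the equivalence $\fib(Q\beta)\simeq\Omega QZ_{j+1}$. So the map between the homotopy fibres of the two outer columns factors as
$$\fib(\alpha_0)\to\Omega^{\ell+1}Z_{j+1}\to\Omega^{\ell+1}QZ_{j+1}.$$
Set $B_{j+1}=\Omega\,\fib(\alpha_0)$, and let $b_{j+1}$ be the loop of the first map. Applying $\Sigma^\ell\Phi$ to the outer columns and their fibres gives a map of cofibre sequences
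$$\xymatrix{\Sigma^\ell\Phi S^a\ar[r]\ar[d]_{\Sigma^\ell\sigma}&C_j\ar[r]\ar[d]&C_{j+1}\ar[d]\\
L\Sigma^\infty S^{e-1}\ar[r]&L\Sigma^\infty Z_j\ar[r]&L\Sigma^\infty Z_{j+1}.}$$
In both rows, $\Kb_*$ of the first term is concentrated in odd degrees and $\Kb_*$ of the second term in even degrees. Thus $\Kb_1(C_{j+1})=0$, and we have a short exact sequence
$$0\to\Kb_0(C_j)\to\Kb_0(C_{j+1})\to\Kb_1(\Sigma^\ell\Phi S^a)\to0,$$
which maps to the corresponding sequence for the lower row. By (P4), its last term has order $p^{m_{j+1}-j-2}$ and maps injectively. This proves (a) for $j+1$ and completes the induction.
\end{proof}

The dimension of $Z$ is very large compared with $m$. To obtain test complexes whose dimension is linear in that of the bottom cell, we fix $Z$ and take smash powers.

\begin{corollary}\label{cor:smash}
Let $Z$ be as in Theorem~\ref{thm:test}, and let $i,w\geq1$. Then $W=\Sigma^iZ^{\wedge w}$ is a test complex of length $wJ$ on $S^{2mw+i}$. It has fewer than $(J+1)^w$ further cells, and
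$$\cd(W)\geq w(Jm-2J^3).$$
\end{corollary}

\begin{proof}
The cells of $W$, other than the base point, are indexed by sequences $(j_1,\ldots,j_w)$ with $0\leq j_l\leq J$. Let $W^{[s]}$ be the union of those with $\sum j_l\leq s$. The boundary of a cell with index sum $s+1$ lies in $W^{[s]}$. The inclusion $W^{[s]}\subseteq W^{[s+1]}$ is the suspension of a map of connected complexes, and it is injective on homology because all cells have the same parity. By the Bott--Samelson and Milnor--Moore theorems, it is injective on rational homotopy. Hence the attaching maps have finite order.

A stable map $W\to S^{2mw+i}_{(p)}$ of degree $\delta$ on the bottom cell induces a homomorphism $\Lambda(Z)^{\otimes w}\to\Z_p$ that sends $u_0^{\otimes w}$ to $\delta$. It vanishes on all other products $u_{j_1}\otimes\cdots\otimes u_{j_w}$, since these are carried by spheres of higher dimension and the positive stable stems are finite. Let $z\in\Lambda(Z)$ be the element provided by Theorem~\ref{thm:test}. The image of $z^{\otimes w}$ is $\delta\cdot(z^{(0)})^w$, and it lies in $\Z_p$. Thus $v(\delta)\geq w(Jm-2J^3)$.
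\end{proof}

\section{Proof of the Main Results}\label{sec:proofs}

We prove Theorem~\ref{thm:main} first, and then specialize.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d=\dim X$ and $N=\dim Y$. We may assume $N\geq2$. The higher homotopy groups of $F$ are finitely generated, by induction over the cells of $X$. Let $G$ be the identity component of $\Omega^2F$. For $n\geq4$, apply Theorem~\ref{thm:defect} in degree $n-1$ and loop the resulting maps. We find that $G$ has defect at most
$$N(n-1+d)+2\leq N(n+d)$$
in degree $n-2$.

Put $J=2N+1$. Choose $m$ so large that
$$m>2J^3+tJ\qquad\text{and}\qquad(J+1)^{1/2m}\leq2^{\varepsilon},$$
and let $Z$ be the complex of Theorem~\ref{thm:test} for these $m$ and $J$. For large $n$, write $n-2=2mw+i$ with $1\leq i\leq2m$, and put $W=\Sigma^iZ^{\wedge w}$. By Corollary~\ref{cor:smash}, $W$ is a test complex on $S^{n-2}$ of length $s=wJ$, and
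$$\cd(W)-st\ \geq\ w(Jm-2J^3-tJ)\ \geq\ w(2mN+1).$$
On the other hand,
$$N(n+d)\leq2mNw+N(2m+2+d).$$
Thus $\cd(W)>N(n+d)+st$ as soon as $w>N(2m+2+d)$, which holds for all large $n$.

The number of cells of $W$ outside the bottom sphere is less than $(J+1)^w\leq2^{\varepsilon n}$. Proposition~\ref{prop:criterion} now gives $j<\dim W$ with
$$\tau_t\big(\pi_{j+2}(F)\big)=\tau_t\big(\pi_j(G)\big)\geq2^{-\varepsilon n}\rho_{n-2}(G)=2^{-\varepsilon n}\rho_n(F).$$
Since $\dim W\leq2m+w\dim Z$, we have $j+2\leq cn$ for a constant $c$ independent of $n$.

Finally, suppose $\rho_n(F)\neq0$ for infinitely many $n$. For each $t$, the inequality then shows that some $\tau_t(\pi_j(F))$ is positive. So $F$ has no exponent at $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Moore}]
Take $X$ to be a point in Theorem~\ref{thm:main}. Each $\rho_n(Y)$ is finite, so the hypothesis means that infinitely many of them are non-zero.
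\end{proof}

\section{Consequences and Examples}\label{sec:consequences}

Our first consequence is that the rational dichotomy can be recognized from torsion alone.

\begin{corollary}\label{cor:dichotomy}
For a simply connected finite complex $Y$, the following are equivalent:
\begin{enumerate}
\item $Y$ is elliptic;
\item $Y$ has an exponent at some prime;
\item $Y$ has an exponent at all but finitely many primes.
\end{enumerate}
\end{corollary}

\begin{proof}
McGibbon and Wilkerson \cite{M-W} proved that (1) implies (3), using the exponent theorem for spheres \cite{C-M-N}. Clearly (3) implies (2), and (2) implies (1) by Theorem~\ref{thm:Moore}.
\end{proof}

\begin{example}
By Halperin \cite{Hal}, an elliptic complex has non-negative Euler characteristic and its rational cohomology satisfies Poincar\'e duality. A simply connected finite complex that fails either condition therefore has $p$-torsion of unbounded order in its homotopy groups for every $p$. This conclusion requires no information about attaching maps or about torsion in homology.
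\end{example}

We turn to the amount of torsion. Recall from \cite[Sec.~33]{F-H-T} that if $Y$ is hyperbolic, there is a constant $C>1$ with
\begin{equation}\label{eq:FHT}
\sum_{n\leq k}\rho_n(Y)\geq C^k\quad\text{for all large }k.
\end{equation}

\begin{corollary}\label{cor:growth}
Let $Y$ be a simply connected hyperbolic finite complex. For every prime $p$ and every $t\geq0$,
$$\liminf_{k\to\infty}\ \frac1k\log\sum_{j\leq k}\tau_t\big(\pi_j(Y)\big)>0.$$
\end{corollary}

\begin{proof}
For large $k$, use \eqref{eq:FHT} to choose $n\leq k$ with $\rho_n(Y)\geq C^k/k$. Then $n\to\infty$ with $k$. Apply Theorem~\ref{thm:main} with $X$ a point and $2^\varepsilon=C^{1/2}$. It gives $\sum_{j\leq ck}\tau_t(\pi_j(Y))\geq C^{k/2}/k$ for all large $k$, and the claim follows.
\end{proof}

For function spaces, \eqref{eq:ranks} turns Theorem~\ref{thm:main} into a criterion that can be checked on Sullivan models.

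\begin{corollary}
Let $X$ be a connected nilpotent finite complex and $Y$ a simply connected finite complex. If $H_n\big(\Der(\mathcal M_Y,\mathcal M_X;\mathcal M_f)\big)\neq0$ for infinitely many $n>0$, then $\map(X,Y;f)$ has an exponent at no prime.
\end{corollary}

This applies, for instance, to the identity component of the monoid of self-equivalences of $Y$. The null component $\map(X,Y;0)$ contains $Y$ as a retract, so for $Y$ hyperbolic it is covered by Theorem~\ref{thm:Moore}. Other components need not contain $Y$ as a retract.

\begin{example}
Let $Y$ be hyperbolic, let $k\geq2$, and let $F=\map(S^k,Y;f)$ for any $f$. The evaluation fibration gives an exact sequence
$$\pi_{n+1}(F)\to\pi_{n+1}(Y)\to\pi_{n+k}(Y)\to\pi_n(F).$$
If $\rho_n(F)=0$ for all large $n$, then $\rho_{n+1}(Y)=\rho_{n+k}(Y)$ for all large $n$. The ranks $\rho_n(Y)$ would then be bounded, contrary to \eqref{eq:FHT}. Hence no component of $\map(S^k,Y)$ has an exponent at any prime.
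\end{example}

We finish by recording what Proposition~\ref{prop:Hurewicz}, with $m=n$, says about homotopy groups. The bound is independent of the space, and no finiteness is assumed.

\begin{corollary}
Let $Y$ be any simply connected space and $n\geq1$. There is a natural homomorphism
$$\kappa\colon H_n(\Omega Y;\Z_{(p)})\to\pi_n(\Omega Y)\otimes\Z_{(p)}$$
whose composite with the Hurewicz homomorphism is multiplication by $p^{n+1}$.
\end{corollary}

\end{document}
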